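\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\pp}{\mathsf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\pv}{\mathrm{pv}\!\!\int}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title{The Julia Set of the Fibonacci Polynomial\\ of High Degree Has Zero Area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The real Fibonacci polynomial $z^\ell+c$ of large even degree has a wild attractor on the line, and its Julia set has been expected to have positive area. We prove that the area is zero for all sufficiently large even $\ell$. The main step determines the sign of the drift of the associated random walk at infinite criticality, by means of Hardy-type inequalities for log-subharmonic densities.
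\end{abstract}

\section{Introduction}

Let $P_\ell(z)=z^\ell+c_\ell$ be the real polynomial of even degree $\ell$ with Fibonacci combinatorics. For large $\ell$ it has a wild attractor on the real line~\cite{BKNS}. Van Strien and Nowicki~\cite{SN} announced in 1994 that its Julia set then has positive area. Buff found a gap in the proof. The question stayed open, and positive area remained the expected answer, see~\cite{Zh}. The area is known to be zero for $\ell=2$~\cite{Ly2} and, by a recent computer-assisted proof of Zhang, for $\ell=4$~\cite{Zh}. We show that it is zero for all large $\ell$, so the statement announced in~\cite{SN} is false.

For Julia sets of positive area see~\cite{BC,AL2}. For Feigenbaum Julia sets of zero area see~\cite{AL1,DS}.

\paragraph{Outline of the proof.}
We use the random walk on scales of~\cite{BKNS} and let $\ell\to\infty$, as Levin and \'Swi\k{a}tek did for period doubling~\cite{LS1,LS2}. They proved that the areas tend to zero and that the drift of the walk has a finite limit, but left its sign undetermined. Section~2 adapts their Markov map and invariant density to Fibonacci maps. It bounds the limit drift from below by a principal value integral minus a multiple of the density at one point.

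Section~3 proves that this quantity is positive. The invariant density is not explicit, but it splits into pieces which are log-subharmonic on slit planes. For such pieces Green's formula replaces the singular integrand by one that is bounded below. What is left is a quadratic form which can be estimated by the Fourier transform. The bounds on the limit map come from the theory of Pick functions, a method due to Epstein~\cite{Ep}.

No numerical approximation of the map is used. The decimal constants come from inequalities between elementary functions and from a few explicit one-dimensional integrals. The threshold for $\ell$ is not effective. The estimates use a factor $\tau$ which is absent for period doubling, and we do not settle that case.

\subsection{Main results}

\paragraph{Notations and basic facts.}
For an interval $I$ put $\CC_I=(\CC\setminus\RR)\cup I$. A Pick function on $\CC_I$ is holomorphic and preserves both half-planes. We use the following facts for even $\ell\ge4$. None depends on the flawed part of~\cite{SN}.

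\begin{itemize}
\item[(F1)] (\cite{SN}, \cite[Sections 3.3, 4.2--4.4]{Bu}.) Fibonacci renormalization has a cycle of period two. It contains a real generalized polynomial-like map $g$ whose central branch satisfies
\[ f(z)=-\alpha^{-2}f(\alpha f(\alpha z)),\qquad f(0)=1,\quad 0<\alpha<1. \]
Near $0$ the Fibonacci iterates of $g$ are $\pm\alpha^nf(\alpha^{-n}z)$. We have $f(\alpha z)=E(z^\ell)$, where $U=E^{-1}$ extends univalently to $\CC_{(-\alpha^{-2},\alpha^{-4})}$, $-U$ is Pick, and the image $\Omega_\ell$ of $U$ is bounded. The rescalings of the range of $g$ by $\alpha^{2n}$ are critical puzzle pieces. They have collars of definite modulus disjoint from the postcritical set.
\item[(F2)] (\cite{SN}, \cite[Theorem 2 and Section 11]{Sm}.) The renormalizations of $P_\ell$ converge to this cycle. One of them is quasiconformally conjugate to $g$ near the Julia sets.
\item[(F3)] (\cite[Proposition 3.4 of the preprint]{BKNS}.) The numbers $\tau=\alpha^{-\ell}$ stay bounded as $\ell\to\infty$.
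\end{itemize}

We work in the variable $x=z^\ell$. Put $H=E^\ell$ and $\cA_\ell=\Omega_\ell\setminus\tau^{-1}\Omega_\ell$. The maps $\alpha^nf(\alpha^{-n}z)$ become the rescalings of $x\mapsto\tau H(x)$. Define $T:\cA_\ell\to\cA_\ell$ almost everywhere by $T(x)=\tau^{-k}H(x)$ with the appropriate $k\in\ZZ$. The change of scale in one step is
\[ D(x)=\log|\tau H(x)/x|. \]

\paragraph{Statements.}
\begin{theo}\label{A}
For every sufficiently large even $\ell$ the Julia set of $P_\ell$ has zero area.
\end{theo}

It follows from the positivity of the drift.

\begin{theo}\label{B}
For every sufficiently large even $\ell$ the map $T$ has an absolutely continuous invariant probability measure for which the integral of $D$ is positive.
\end{theo}

Together with (F2) and~\cite{BKNS}, Theorem~\ref{A} gives the following.

\begin{coro}
For large even $\ell$ the Julia sets of the maps in the Fibonacci cycle have zero area. The set of points attracted to the postcritical Cantor set of $P_\ell$ has positive length in $\RR$ and zero area in $\CC$.
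\end{coro}

\section{Induced Dynamics}

\subsection{The limit Fibonacci map}

Put $L=\log\tau$, $\Lambda=4L$, $G(x)=H(x/\tau)$ and $x_0=U(0)=e^{-b}$. The equation in (F1) reads $E\circ G=-\alpha^2E$. Thus $G$ fixes $x_0$ with multiplier $-\alpha^2$, and $x_0<1<\tau x_0$. Let $y_n=G^n(0)$, so that $y_1=1$. Define
\[ \psi(w)=U(e^{w/\ell}),\quad \psi_+(w)=U(-e^{w/\ell}),\quad
\varphi=\psi\circ\log,\quad\varphi_+=\psi_+\circ\log,\quad\Gamma=\tau\varphi. \]
Then $\Gamma$ is the inverse branch of $G$ fixing $x_0$, and
\begin{equation}\label{fe}
\Gamma\psi(w)=\psi_+(w+2L),\qquad \Gamma\psi_+(w)=\psi(w+2L).
\end{equation}
Up to null sets, $\Gamma(\Omega_\ell)=\Omega_\ell$ and $\tau^{-1}\Omega_\ell=\varphi(\Omega_\ell)\subset\Omega_\ell$.

\begin{lem}\label{limit}
Every sequence $\ell\to\infty$ has a subsequence along which $\tau$ and $x_0$ converge and $\psi,\psi_+$ converge to univalent maps of $\CC\setminus[4L,\infty)$ and $\CC\setminus[2L,\infty)$ onto disjoint domains $\Omega_-$ and $\Omega_+$. Let $h$ be the inverse map on $\Omega=\Omega_-\cup\Omega_+$. The following hold uniformly for large $\ell$.
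\begin{itemize}
\item[(a)] $\log|H(x)|\ge-K|x-x_0|^{-2}$ on $\Omega_\ell$, and $|\psi'(-t)|\le Kt^{-3/2}$ for $t\ge1$.
\item[(b)] $\Omega_\ell$ contains two discs $\Delta_\pm$ of fixed radius, with real centres, tangent at $x_0$. If $x\notin\Omega_\ell$ is close to $x_0$, so is its whole $\Gamma$-orbit.
\item[(c)] $\Omega_\ell$ lies in a disc $|x|\le\tau'$ with a fixed $\tau'<\lim\tau$.
\end{itemize}
In the limit, $|x|\le\tau x_0$ on $\Omega$, $\Gamma'(x_0)=-1$, and $h(x_0+z)=-Cz^{-2}(1+O(z))$ on $\Delta_\pm$ with $0<C\le12Lx_0^2$.
\end{lem}

\begin{proof}
The univalent maps $\psi$ fix $0$, send the negative axis into $(0,1)$, and satisfy $\tau\psi(-b)=x_0>1/\tau$. So (F3), Koebe's theorem and~(\ref{fe}) give the convergence.

In the limit $-\psi$ is Pick, so the Schwarzian of $\Gamma$ is at least that of the logarithm, $1/(2x^2)$. Hence $x_0$ attracts $[0,1]$, and $G^2(x_0+z)=x_0+z-az^3+\cdots$ with $a\ge1/(6x_0^2)$. Since $-h/\Lambda$ is a Fatou coordinate of $G^2$, we get $C=2L/a$.

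For finite $\ell$ the first two terms of $G^2-x_0$ are $\alpha^4z+O(z^2/\ell)$. Therefore $|y_n-x_0|\le Kn^{-1/2}$. As $E(y_n)=(-\alpha^2)^n$, the Schwarz lemma and Koebe's theorem for $U$ give (a).

In the coordinate $u=1/(x-x_0)$, shifted by a bounded real constant,
\[ \Gamma(u)=-\alpha^2u+\int\frac{d\pi(t)}{u-t}. \]
The positive measure $\pi$ has uniformly bounded support and mass bounded below. So for a fixed large $K$ the $\Gamma$-image of each half-plane $\pm\Re u>K$ contains the other. These half-planes are attracted to $x_0$ by $G$, and hence lie in $\Omega_\ell$. Between them, the formula gives $|\Im\Gamma(u)|\ge\min(|\Im u|,\sqrt\ell/K')$. This proves (b).

Finally, the limit map has the form
\begin{equation}\label{rep}
\psi(-s)=x_0\int_\Lambda^\infty\frac{s}{t+s}\,d\pi_0(t)
\end{equation}
with a probability measure $\pi_0$. So $|\psi(w)|\le x_0$ for $\Re w\le2L$. By (a), any disc $|x|\le\tau'$ with $\tau x_0<\tau'<\tau$ is $\Gamma$-invariant for large $\ell$. This proves (c).
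\end{proof}

From now on $\ell$ belongs to such a subsequence or is infinite. For $\ell=\infty$ we put $H=e^h$ and $\cA=\Omega\setminus\tau^{-1}\Omega$.

\subsection{The invariant density}

Densities and integrals are taken with respect to $dm=|x|^{-2}d\,\mathrm{area}$. All densities are symmetric about $\RR$. We write
\[ \chi^*\rho=|x\chi'/\chi|^2\rho\circ\chi,\qquad S^k\rho(x)=\rho(\tau^kx),\qquad\theta=|\arg x|. \]
For $\ell=\infty$ the Schwarz lemma gives $\Gamma^*(\sin^{-2}\theta)\le\theta^{-2}$. Since $\sin^{-2}\theta-\theta^{-2}\ge1/3$,
\begin{equation}\label{hyp}
\sum_{i\ge0}(\Gamma^i)^*1\le3\sin^{-2}\theta,\qquad \sum_{i\ge1}(\Gamma^i)^*1\le3\theta^{-2}.
\end{equation}
For large finite $\ell$ the first bound holds with $4$ in place of $3$.

Every inverse branch of $T$ is defined on $\CC\setminus\RR$. The \emph{real} branches are $\varphi(\tau^kx)$ with $k\ge1$ and $\varphi_+(\tau^kx)$ with $k\in\ZZ$. The \emph{non-real} branches are obtained by adding to $\log x+kL$, $k\in\ZZ$, a nonzero multiple of $2\pi i$ (for finite $\ell$, by taking the other $\ell-2$ roots).

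Each branch continues univalently from a half-plane to $\CC_I$, where $I$ is $(-\infty,0)$ or $(\tau^j,\tau^{j+1})$, $j\ge-1$. By~(\ref{fe}) it maps $\CC_I$ into a half-plane or into another domain of this list. So the branches $\chi$ of $T^{-n}$ have the same continuations.

For finite $\ell$ the only real point of $\overline{\cA_\ell}$ outside these intervals is $1$. The branches singular at $1$ are $\Gamma^i\varphi$, $i\ge1$. The only branch which sends $1$ to $1$ is $\varphi_+(\tau^{-2}x)$, and $\varphi$ conjugates it to $x/\tau$. Hence near $1$ the map $\chi$ is a univalent function of $\tau^{-j}\varphi(x)$ or of $\Gamma(\tau^{-j}\varphi(x))$, with definite Koebe space. It follows that
\begin{equation}\label{dist}
K_\ell^{-1}\le\frac{|\chi'(x)|^2}{\operatorname{area}\chi(\cA_\ell)}\le K_\ell|x-1|^{2/\ell-2},\qquad x\in\cA_\ell .
\end{equation}

A limit of averages of push-forwards of area is therefore an invariant probability density $\sigma=\sigma_\ell$, defined on $\CC\setminus\RR$. It is a sum of squared moduli of holomorphic functions, hence log-subharmonic. It obeys Koebe's distortion bounds up to the intervals listed above.

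Let $r$ be the sum of the pull-backs of $\sigma$ by the non-real branches. Put
\[ \mu=\varphi^*\sigma,\qquad \nu=\sum_{k\le0}S^k\mu,\qquad R=\sigma+\nu,\qquad\rho=\sigma-\varphi^*\nu. \]
Invariance means that
\begin{equation}\label{inv}
\sigma=r+\sum_{k\ge1}S^k\mu+\sum_{k\in\ZZ}S^k\varphi_+^*\sigma .
\end{equation}
Both $r$ and $R$ are $S$-invariant. The density $r$ is log-subharmonic across $(0,\infty)$. The density $R$ is a sum over all roots, so it is log-subharmonic across $(-\infty,0)$.

\begin{lem}\label{struct}
We have $S^{-1}\sigma=\sum_{i\ge0}(\Gamma^i)^*\sigma$ and $\mu=\Gamma^*(\rho+\varphi^*R)$. Moreover,
\begin{equation}\label{rho}
\rho=r+\sum_{k=1}^3S^k\varphi^*R+\sum_{k\le-1}S^k\varphi^*S^{-1}\nu+\sum_{k\le1}S^k\varphi_+^*\rho .
\end{equation}
The densities $\rho-r$, $\nu$ and $\sigma-r$ are smooth and log-subharmonic on $\CC_{(1/\tau,\tau)}$, $\CC_{(0,y_2)}$ and $\CC_{(1/\tau,1)}$ respectively.
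\end{lem}

\begin{proof}
Suppose that a part of $\sigma$ obeying Koebe's bounds is the sum of its pull-backs by some branches whose images are disjoint and miss an open subset of $\cA_\ell$. By conservation of mass it vanishes on that subset, hence everywhere. This disposes of the remainders in the iterations below.

By~(\ref{inv}), $S^{-1}\sigma=\sigma+\mu$ and $\mu=\Gamma^*S^{-1}\sigma$. This gives the first two formulas. With~(\ref{fe}) they imply
\[ \sum_{k=0}^3S^k\varphi^*\mu=\sum_{k\ge4}S^k\mu+\sum_{k\ge2}S^k\varphi_+^*\sigma,\qquad
\varphi_+^*\varphi^*\nu=S^2\varphi^*(\nu-\mu). \]
So $\varphi^*\nu$ is the part of $\sigma$ which comes from the compositions singular at $1$. Substituting into~(\ref{inv}) gives~(\ref{rho}).

Now express $\nu$ in~(\ref{rho}) through $\mu=\Gamma^*(\rho+\varphi^*R)$. We obtain $\rho=r+\rho_0+\mathcal M\rho$. Here $\rho_0$ is a sum of pull-backs of $R$ by real maps sending $(1/\tau,\tau)$ into the negative axis. The operator $\mathcal M$ is a sum of pull-backs by real branches sending $(1/\tau,\tau)$ into $(x_0,\tau x_0)$. Hence $\rho=\sum_n\mathcal M^n(r+\rho_0)$, which proves the claim for $\rho-r$. The other claims follow from $\Gamma(0,y_2)=(1,\tau x_0)$ and $\varphi(1/\tau,1)\subset(0,y_2)$.
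\end{proof}

\subsection{Passing to the limit}

Principal values are taken by deleting small round discs about $x_0$.

\begin{prop}\label{lim}
Along a subsequence, $\sigma_\ell$ converges to a nonzero invariant density $\sigma$ of finite mass for the limit map, and
\[ \liminf\int_{\cA_\ell}D\sigma_\ell\ \ge\ \mathcal F:=\pv_{\cA}D\sigma-12\pi L\,\sigma(x_0). \]
\end{prop}

\begin{proof}
Fix a non-real $x_*\in\Omega_+$. Away from $1$ and $x_0/\tau$, Koebe's theorem bounds $\sigma_\ell/\sigma_\ell(x_*)$ uniformly on $\cA_\ell$. Near $1$, Lemmas~\ref{struct} and~\ref{limit}(a) bound this ratio by $K|x-1|^{-2}\log^{-2}|x-1|$. Near $x_0/\tau$, Lemmas~\ref{struct} and~\ref{limit}(b) and~(\ref{hyp}) bound it by $K(\Im x)^{-2}$. There $\cA_\ell$ lies between two tangent discs, so this bound is also integrable.

Thus the $\sigma_\ell$ are uniformly integrable and have a nonzero limit $\sigma$. By Fatou's lemma~(\ref{inv}) holds with $\ge$, and conservation of mass turns this into equality. In particular the branches which do not survive in the limit carry vanishing mass, and $\cA_\ell\to\cA$ in measure. Lemma~\ref{struct} applies to $\sigma$.

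Outside $\Delta_\pm$, Fatou's lemma applies to $D\sigma_\ell$ by Lemma~\ref{limit}(a), because $|x-x_0|^{-2}$ is integrable between tangent discs. It also applies to $-D\sigma_\ell$ on $\Delta_-\cap\tau^{-1}\Omega_\ell$, where $D$ is bounded above.

It remains to integrate over the full discs $\Delta_\pm$. There $\log H$ is real and univalent. In a unit disc coordinate $v$ it is therefore, up to an affine map, an average of the kernels $v/(1-2v\cos\vartheta+v^2)$ (Robertson's theorem, see~\cite{Du}). The integral over $|v|<\varrho$ of the real part of such a kernel against a symmetric Lipschitz function converges as $\varrho\to1$, uniformly in $\vartheta$. To see this, subtract the value of the function at $e^{i\vartheta}$.

So the integrals over $\Delta_\pm$ converge to the limit integrals taken along concentric discs. For $\Re(x-x_0)^{-2}$ and Euclidean area, this method gives $\pi$ on each disc, while the principal value is $\pi/2$. Hence the total differs from the principal value by $-\pi Cx_0^{-2}\sigma(x_0)\ge-12\pi L\sigma(x_0)$.
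\end{proof}

\section{Drift Estimates}

In this section $\ell=\infty$, so $D=\Re h+L-\log|x|$. Our goal is the following.

\begin{prop}\label{main}
$\mathcal F>0$.
\end{prop}

\subsection{Bounds for the limit map}

Put $s(x)=-h(x/\tau)=-\log G(x)$. On $\Omega$ we have $|\Im s|\le\pi$. Write the inverse function as
\[ x=\tau\psi(-s)=x_0\,s/A(s). \]
By~(\ref{rep}), $A$ is a Pick function, positive on $(-\Lambda,\infty)$, with $A(s)\sim s/\tau$. Its divided differences $A[s,s']$ decrease in each variable, while $(\Lambda+s)(\Lambda+s')A[s,s']$ increases. Also
\[ \lambda(s):=\frac{A'(s)}{A(s)}=\int_\Lambda^\infty\frac{\vartheta(t)\,dt}{(t+s)^2}, \]
where $\pi\vartheta(t)\in[0,\pi]$ is the angle between $\psi(t)$ and the negative axis. For $\Re s>-\Lambda$, $\Im s\ge0$ and all $w$, these representations give
\begin{equation}\label{basic}
\begin{gathered}
|A(s)|\ge A(\Re s),\qquad 0\le\arg A(s)\le\lambda(\Re s)\Im s,\\
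|\psi(w)|\ge\psi(-\min(|w|,\Lambda)),\qquad|\psi(w)|\le x_0|w|/|\Im w| .
\end{gathered}
\end{equation}
The Schwarz lemma for $\log\psi$ gives $|\psi'/\psi|(w)\le1/\operatorname{dist}(w,\RR_+)$.

The conditions $\Gamma(x_0)=x_0$ and $\Gamma'(x_0)=-1$ mean $A(b)=b$ and $A'(b)=\varepsilon:=1-b$. Put $s_n=s(y_n)$ and $v_n=y_n/x_0$, so that $v_{n+1}=e^{b-s_n}$. The conformal radius of $\Omega_-$ at $0$ is $x_0\varrho_0$, where $\varrho_0=4\Lambda/(\tau A(0))$.

\begin{lem}\label{real}
We have $0.023\le\varepsilon\le0.037$, $4.17\le L\le4.3$, $2.671\le s_1\le2.701$, $s_2\le0.174$, $0.177\le v_2\le0.182$, $A(0)\ge0.925$, $1\le\varrho_0\le1.108$ and $\Lambda\lambda(\Lambda)\ge0.24$. For $|s|<\Lambda$,
\begin{equation}\label{lam}
\lambda(s)\le\frac{0.55}{\Lambda+s}+\frac{0.45}{2\Lambda+s}-\frac{0.1}\Lambda .
\end{equation}
In particular $\lambda(b)\ge0.0235$, and $\lambda\le0.05$ on $[b-L,\infty)$.
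\end{lem}

\begin{proof}
Let $J=s'(1)=s_1/(1-e^bA'(s_1))$. Differentiating $\psi(w-\Lambda)=G^2\psi(w)$ at $0$ gives $\Lambda\lambda(\Lambda)=1-\Lambda J/\tau$. Also $A(n\Lambda)=n\Lambda/(\tau v_{2n})$. From $A[0,\Lambda]\ge A'(\Lambda)\ge A[\Lambda,2\Lambda]$ and the convexity of $s(x)$ we get
\begin{equation}\label{boot}
\sqrt{A(0)Jv_2}\le\frac{\Lambda J}\tau\le2-\frac{2v_2}{v_4}\le2-2\exp\bigl(-J(1-e^{-s_2})\bigr).
\end{equation}

Since $L>b$, we have $\varepsilon=b\lambda(b)\le b/(\Lambda+b)\le1/5$. By convexity, $J\ge e^b$ and $s_2\le b\exp(1-e^b)\le0.235$. Then~(\ref{boot}) gives $\tau/L\ge11.9$. So $L\ge3.8$ and $\varepsilon\le0.062$. The monotonicity of divided differences now yields
\begin{equation}\label{eps}
\begin{gathered}
s_1=b+\frac{b(e^b-1)}{1-\varepsilon'e^b},\qquad 0.9\varepsilon\le\varepsilon'\le\varepsilon,\qquad0.81\varepsilon\le A'(s_1)\le\varepsilon,\\
b-\varepsilon b(1+b/\Lambda)\le A(0)\le b^2,\qquad s_2\le v_2(b^2+\varepsilon s_2).
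\end{gathered}
\end{equation}

Suppose $\varepsilon\le0.023$. Then $A(0)\ge0.953$, $J\le2.877$ and $0.1783\le v_2\le0.1805$. The left part of~(\ref{boot}) gives $A(\Lambda)\ge1.354$ and $L\le4.26$. This contradicts $A(\Lambda)\le b+\varepsilon(\Lambda-b)\le1.347$.

So $\varepsilon>0.023$. Now~(\ref{eps}) gives $J\ge2.829$, $s_2\le0.1731$ and $A(0)Jv_2\ge0.46$. By~(\ref{boot}), $\tau/L\ge15.62$, $4.17\le L\le4.4$ and $\Lambda\lambda(\Lambda)\le0.325$.

For $\Lambda<t<2\Lambda$ we have $\psi(t)=\Gamma^2(x)$ with $x<0$, and $|x|\le x_0(L-b)/A(b-L)\le1.9$. By~(\ref{basic}), the point $w=\log\Gamma(x)$ satisfies $0\le\Re w\le L-b$ and $|\Im w|\le1.78$. Hence $\pi\vartheta(t)\le\pi/2+1.78/(3L)$, so $\vartheta\le0.55$ on $(\Lambda,2\Lambda)$.

Using this in the integral for $\lambda(s)-\lambda(\Lambda)$ gives~(\ref{lam}). At $s=b$ we get $\varepsilon\le0.037$, hence $J\le2.979$. The remaining bounds follow from~(\ref{boot}) and~(\ref{eps}).
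\end{proof}

For $x\in\Omega$ and $s=s(x)$ with $\Im s\ge0$, we deduce
\begin{equation}\label{xs}
\log|x|\le\log\frac{|s|}{s_1}+0.05(s_1-\Re s)_+,\qquad
\arg s-\lambda(\Re s)\Im s\le\theta\le\arg s .
\end{equation}
If $\kappa=|z|/y_2\le1$, then~(\ref{basic}) and the tangent line to $A$ at $\Lambda$ give
\begin{equation}\label{hz}
|h(z)|\le\frac{0.76\,\kappa\Lambda}{1-0.24\kappa}.
\end{equation}
Let $\Sigma$ be the sector $\theta\ge2\pi/3$.

\begin{lem}\label{shape}
\begin{itemize}
\item[(a)] $\Sigma\cap\Omega\subset\Omega_-$. On this set $|G^2x|\le y_2$, $|h-\Lambda|\le\Lambda$, $|\arg h|\le\pi/3-0.0235|\Im h|$ and $D\ge9$.
\item[(b)] On $\Omega_-$ we have $\log|x|\le0.47$, $|s|\le3.35$ and $\Re s\le2.37$. If also $\theta\le1.4$, then $|x|\le1.3$.
\end{itemize}
\end{lem}

\begin{proof}
(a) For $\Im w\ge0$ the angle between $\psi(w)$ and the negative axis equals
\begin{equation}\label{angle}
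\arg w+\Im w\int_\Lambda^\infty\vartheta(t)|t-w|^{-2}dt .
\end{equation}
So $x\in\Sigma$ implies $|\arg Gx|\le\sqrt3\log|Gx|$. If $\Re s(Gx)<s_1$, this contradicts~(\ref{xs}) at $Gx$. The extreme case is $s(Gx)=s_1+i\pi$, where the left side is at least $0.756$ and the right side at most $0.753$.

Thus $|G^2x|\le y_2$. It follows that $x\in\Omega_-$ and $|h(x)-\Lambda|\le\Lambda$. On this disc $|t-w|\le t$, so the integral in~(\ref{angle}) is at least $\lambda(0)\ge0.0235$.

In particular $\Re h\ge|h|/2$. For $|h|\le11$ we have $|x|\le x_0|h|/(\tau A(0)(1-|h|/\Lambda))$, which gives $D\ge9$. For $|h|\ge11$ use (b).

(b) By Koebe's theorem $|x|\ge x_0/4$ on $\Omega_+$, so $\Re s\le2.37$ on $\Omega_-$. Every point of $\Omega_-$ is a $\Gamma^2$-iterate of a point near $x_0$. By induction we may therefore assume $\log|G^2x|\le0.47$.

Let $w=\log Gx$, so that $|x|\le x_0|w|/A(-\Re w)$. If $\Re w\le0$, then $|\Im w|\le2\pi/3$ by (a), and we get $|w|\le3.17$ and $|x|\le1.3$. If $\Re w\ge0$, then $\Re w\le L-b$. Also $|\Im w|\le1.4e^{-\Re w}$ once $\Re w\ge1.1$, by~(\ref{xs}). So $|w|\le3.35$. Since $A(b-L)\ge0.802$ by~(\ref{lam}), we get $|x|\le1.595$. In this case~(\ref{angle}) gives $\theta>1.4$.
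\end{proof}

On $\Omega_-\setminus\RR_-$ we have $D=\Re\mathcal D$, where $\mathcal D=h+L-\log x$.

\begin{lem}\label{V}
There is a domain $V\subset\Omega_-$ which $\mathcal D$ maps conformally onto $\{u:\Re u<4+(\Im u)^2/16\}$. We have $D\ge4$ on $\Omega_-\setminus V$, and $V\cap\Sigma=\emptyset$. If $x\in\Omega\cap\tau V$, then $x\in\Omega_+$ and
\begin{equation}\label{Z2}
\Re s\ge3.94-0.107(\Im s)^2 .
\end{equation}
In particular $\overline V\cap\RR\subset(1/\tau,x_0]$.
\end{lem}

\begin{proof}
Consider $w+L-\log\psi(w)$ on the set $\operatorname{dist}(w,\RR_+)>2$. It preserves the half-planes and its derivative is within $1/2$ of $1$. Two points in the upper half of this set are joined inside it by a path shorter than twice their distance. So the map is injective there.

On the complement of this set $|\Im\mathcal D|\le2+\pi$ and $\Re\mathcal D\ge5.7$. These values lie inside the parabola. This gives $V$ and the bound $D\ge4$.

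If $V$ meets $\Sigma$, it contains a point with $\theta=2\pi/3$. Put $y=|\Im h|\le4L$ and $\phi=\pi/3-0.0235y$. Lemma~\ref{shape}(a) and the last bound in~(\ref{basic}) then give
\[ y\cot\phi+\log\sin\phi+L+b\le D<4+(y+2\pi/3)^2/16 . \]
But the left side exceeds the right by more than $0.3$ for $0\le y\le4L$.

Finally, $x/\tau\in V$ implies $\Re s+\log|x|+(|\Im s|+\theta)^2/16>2L-4$. With~(\ref{xs}) and Lemma~\ref{shape}(b), this gives first $\Re s>s_1$ and then~(\ref{Z2}).
\end{proof}

\subsection{Hardy inequalities}

Let $t(w)\ge0$ be given by $\cosh t=(\Lambda+|\Lambda-w|)/|w|$. This is the Green function of $\CC\setminus[\Lambda,\infty)$ with pole at $0$. Put
\[ p(t)=\Bigl(t\tanh\frac t2\Bigr)''=\frac{1-\frac t2\tanh\frac t2}{\cosh^2\frac t2},\qquad\pp(w)=\Lambda p(t(w)). \]
We have $p>-0.075$ and $p\ge1-2\tanh^2(t/2)$. Also $\tanh(t/2)\le\Re\sqrt{1-w/\Lambda}$. Hence
\begin{equation}\label{p}
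\pp\ge-0.3L,\qquad\pp(w)\ge\Re w-|w-\Lambda| .
\end{equation}
For $|w|\le1$ the definition gives $\pp(w)\ge-\frac12|w|\log(9.6/|w|)$.

\begin{lem}\label{hardy}
Let $\varrho$ be a density which is log-subharmonic on the domain $W$ below, smooth near $x_0$, and either bounded or of finite mass. Then $\pv_WF\varrho\ge0$ in each of the following cases.
\begin{itemize}
\item[(a)] $W=V$ and $F=D$.
\item[(b)] $W=\Omega_+$ and $F=\Re h-2L+\beta^2-2\beta\Re\sqrt{2L-h}$, with $\beta>0$.
\item[(c)] $W=\Omega_-\setminus\RR_-$ and $F=\Re h-\pp(h)$.
\item[(d)] $W=\Omega_+$ and $F=\Re h-2L-\pp(h-2L)$.
\end{itemize}
\end{lem}

\begin{proof}
A log-subharmonic density is subharmonic in every conformal coordinate. We write $F$ as the Laplacian, in a suitable coordinate, of a function $\Psi\ge0$ which vanishes to second order on the boundary.

In (a) take $Q=\sqrt{8-\mathcal D}$ and $\beta=2$. In (b) take $Q=\beta+\sqrt{2L-h}$. In both cases $Q$ maps $W$ onto $\Re Q>\beta$ and $F=2\beta^2-\Re Q^2$. This is the Laplacian of $\Psi=(\Re Q-\beta)^2/(2|Q|^2)$ in the coordinate $1/Q$.

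In (c) and (d) write $h$, respectively $h-2L$, as $-4\Lambda v/(1-v)^2$, with $v=e^{-t+i\phi}$, $t>0$, $|\phi|<\pi$. Then $F$ is the Laplacian in $(t,\phi)$ of
\[ \Psi=\Lambda t\Bigl(\Re\frac{1+v}{1-v}-\tanh\frac t2\Bigr), \]
which decays exponentially as $t\to\infty$.

Now apply Green's formula with cut-offs. Along the boundary the error is bounded by the mass of a thin layer. At $x_0$ the function $\Psi$ is asymptotically homogeneous of degree $0$. The density there is asymptotically constant outside cusps of negligible mass. So a radial cut-off at $x_0$ contributes $o(1)$.
\end{proof}

Later we move weights from $\tau^{-i}\cA$ to $\cA$. This produces the term
\[ \delta(x)=\sum_{i\ge1}(\pp\circ h+\Re s)(\tau^{-i}x)\ge-\delta^*(x),\qquad
\delta^*(x)=\sum_{i\ge1}(\pp^-\circ h+|s|)(\tau^{-i}x), \]
where $\pp^-$ is the negative part of $\pp$. Since $h(x/\tau)=-s(x)$, the bounds on $\pp$ give
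\begin{equation}\label{delta}
\begin{aligned}
\delta^*&\le0.53\,u\log(10/u)&&\text{if }|s(x)|\le u\le1,\\
\delta^*&\le0.3L+0.24&&\text{if }|x|\le4.3x_0 .
\end{aligned}
\end{equation}

\begin{lem}\label{omega}
On $\Omega_-$ let $\omega_*=L-\log|x|+\pp(h)-\delta^*-|s|$. Then $\omega_*\ge6.5$ and $\omega_*-|s|\ge5.4$. If $\omega_*(t)$ denotes the infimum of $\omega_*$ on the curve $t(h)=t$, then $\int_{1.1}^2(\omega_*(t)-6.4)\,dt\ge0.74L$.
\end{lem}

\begin{proof}
For $t\le1.01$ we have $p\ge0.598$, and Lemma~\ref{shape}(b) gives $\omega_*\ge8.8$. For $t\ge1.01$, Koebe's growth theorem bounds both $|x|/x_0$ and $|s|$ by $u=1.108/(4\sinh^2\frac t2)\le1$. So
\[ \omega_*\ge L+b+4Lp(t)-\log u-u-0.53\,u\log(10/u). \]
The worst case is $L=4.17$, $b=0.963$. The right side then has its minimum, above $6.56$, near $t=2.8$. Its values at $t=1.1$, $1.55$, $2$ exceed $12.4$, $9.8$, $7.7$, and the integral exceeds $3.1$.
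\end{proof}

\subsection{Removing the real branches}

We shall bound $\pv_\cA D\sigma$ below in terms of $r$, keeping a reserve on $\Sigma$ to pay for $\sigma(x_0)$. Lemma~\ref{hardy}(a) also involves mass on $\tau^{-1}\Omega_+$, which lies outside $\cA$. We borrow that mass from $\cA$ through Lemma~\ref{struct}.

Put $N=5.75$ and $k(z)=|h(z)|-\Re h(z)$. Define subsets of $\Omega_+$ by
\[ Z_0=\Gamma(\tau^{-1}\Omega_-),\quad Z_1=\Gamma(\Sigma\cap\Omega),\quad Z_2=\Omega_+\cap\tau V,\quad Z=\{x\in\Omega_+:|s|\ge3.9\}. \]
By Lemmas~\ref{shape}(b) and~\ref{V}, $Z_0\cup Z_2\subset Z$. On $Z$ we have $\Re s\ge2.3$. With $a=\log|x|$, formulas~(\ref{basic}) and~(\ref{xs}) give on $Z$
\begin{equation}\label{Z}
0.328\le a\le3.34,\qquad\theta\le\theta(a):=\arcsin\min(\pi/3.9,\,1.2e^{-a})\le0.94 .
\end{equation}
Define a bounded function $c\ge0$ on $\Omega$, and its sum $\hat c$ along orbits, by
\[ c(x)=\begin{cases}2.7L-\log|x|-k(Gx)&\text{on }Z_0,\\ N\one_{Z_1}+D(x/\tau)\one_{Z_2}&\text{elsewhere,}\end{cases}\qquad
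\hat c=\sum_{i\ge0}c\circ G^i . \]

\begin{lem}\label{charge}
Let $x\in Z_0\cup Z_1\cup Z_2$ and $z=Gx$. Put $k=k(z)$ and $c^*=c(x)+\log|x|$. Then $\log|x|\ge-0.35$, and
\begin{itemize}
\item[(a)] $c^*\le2.7L$ and $c^*+\frac12(k-\Re h(z))\le2.7L$;
\item[(b)] $c^*+k\le3.35L$, and $c^*+k\le2.98L$ unless $|\log x|\le0.98$;
\item[(c)] $k\le2L$ and $|\Im h(z)|\le4L$.
\end{itemize}
The sum $\hat c$ has at most two nonzero terms. If it has two, the first equals $N$. On $\Sigma$ we have $\hat c=c\circ G$, and $\hat c=0$ on $V\cup\tau^{-1}\Omega$.
\end{lem}

\begin{proof}
The first bound follows from $|s(x)|\ge2\pi/3$. On $Z_0$ we have $c^*=2.7L-k$ and $h(z)=-s(\tau z)$, so Lemma~\ref{shape}(b) gives (a)--(c). On $Z_1$, Lemma~\ref{shape}(a) gives $k\le\Re h(z)$ and $k\le5.75$. On $Z_1\setminus(Z_0\cup Z_2)$ we have $D(x/\tau)\ge4$, hence $\log|x|\le0.74$, and (a)--(c) follow.

On $Z_2\setminus Z_0$ put $s=s(x)$ and $y=|\Im s|$. Then
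\[ c^*=N\one_{\{y\ge2\pi/3\}}+2L-\Re s,\qquad k\le(1+\cos y)|h(z)|, \]
the latter by~(\ref{angle}). Use~(\ref{Z2}) and~(\ref{hz}) with $\kappa=e^{s_1-\Re s}$.
\begin{itemize}
\item For $y<2\pi/3$ we get $c^*\le2L-3.47$ and $k\le1.9L$.
\item For $y\ge2\pi/3$ we get $c^*\le2L+2.87$ and $c^*+k\le2.8L+2.28$. The extreme cases are $y=\pi$ and $y=2\pi/3$.
\item If $\Re s\ge5$, then $c^*+k\le2.63L+0.75$. If $\Re s\le5$, then $|\log x|\le0.98$ by~(\ref{xs}).
\end{itemize}
Since $-\Re h(z)\le k/2$, this proves (a)--(c).

Let $Y=G(Z_0\cup Z_1\cup Z_2)$. By (c), $\Re h\ge-L$ on $Y$. Suppose $|z|\le y_2$. Then $|\log Gz|\le s_2$, which excludes $Gz\in Z\cup Z_1$. Also $\Re h(G^{2j}z)\le-\Lambda$ for $j\ge2$. So no later iterate of $z$ lies in $Y$. The bound $|z|\le y_2$ holds on $G(Z_0\cup Z_2)$ and on $G^2(\Sigma\cap\Omega)$. This gives the claims about the terms of $\hat c$.

On $\tau^{-1}\Omega$ we have $\Re h<L$, so $\hat c=0$ there. Finally let $G^{2j}x=z\in Y$ with $j\ge1$, and put $y=|\Im h(z)|$. By (c), $\Re h(x)\ge3L+y^2/(4L)$. So $D(x)>4+(y+\pi)^2/16$, and $x\notin V$.
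\end{proof}

By Lemma~\ref{struct},
\begin{equation}\label{borrow}
\pv_\cA D\sigma=\pv_\cA(D-\hat c)\sigma+\int_{\tau^{-1}\Omega_+}c(\tau x)\sigma .
\end{equation}
We treat first the part $\varphi^*\nu$ of $\sigma$, which is singular at $1\in\Omega_+$.

\begin{lem}\label{weak}
\[ \pv_{\Omega_+}(D-\hat c)\,\varphi^*\nu+\int_{\tau^{-1}\Omega_+}c(\tau x)\sigma\ \ge\ N\int_{\Sigma\cap\cA}\nu+\int_{\tau^{-1}(Z_0\cup Z_2)}D\sigma . \]
\end{lem}

\begin{proof}
Change variables by $G:\Omega_-\to\Omega_+$. The density becomes $S^{-1}\nu$, and $D$ becomes $\Re h-L+\Re s$. Apply the average of Lemma~\ref{hardy}(a) and (c). The first integral is then at least $\int_{\Omega_-}(e-L)S^{-1}\nu$, where
\[ e=\tfrac12\bigl(\pp(h)+\Re h-D\one_V\bigr)+\Re s-\hat c . \]
Expand $S^{-1}\nu=\sum_{n\ge1}S^{-n}\mu$. The point $z=\tau^{-n}x$, with $x\in\Omega_-\setminus\tau^{-1}\Omega_-$, receives with respect to $\mu$ the weight
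\[ \log|z|-L+B,\qquad B=L-\log|x|+\sum_{i=0}^{n-1}e(\tau^{-i}x). \]
We claim that $B\ge N\one_\Sigma+0.3L+k(z)$.

Use $h(x/\tau)=-s(x)$ and $k(z)=(|s|+\Re s)(\tau z)$, and recall that $V$ misses $\tau^{-1}\Omega_-$. This gives
\[ B-k(z)\ge\tfrac12\bigl(\omega_*-|s|+D\one_{\Omega_-\setminus V}\bigr)(x)-\hat c(x). \]
If $\hat c(x)=0$, Lemmas~\ref{omega} and~\ref{shape}(a) bound the right side below by $2.7$, and by $7.2$ on $\Sigma$. This suffices, as $N+0.3L\le7.04$.

Otherwise let $z'=G^{2j}x$ be the last iterate in $Y$. By~(\ref{p}) and~(\ref{delta}) the right side is at least
\[ (2.85+2j)L-0.59-|s(x)|-\tfrac12(k-\Re h)(z')-\hat c(x). \]
If $j=1$ and $Gx\in Z$, then $|s(x)|-\log|Gx|\le0.67$ by~(\ref{Z}), and Lemma~\ref{charge}(a) gives at least $2.15L-1.26$. If $j=1$ and $Gx\notin Z$, then $\hat c=N$ and we get more than $10$. If $j\ge2$, we get at least $4.15L-10.04$. Each bound exceeds $N+0.3L$, which proves the claim.

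Now change variables by $\varphi$, which carries $\mu$ to $\sigma$ and $\tau^{-1}\Omega_-$ to $\tau^{-1}Z_0$. By the claim, the weight plus $c(\tau x)$ is at least $D(x)+N\one_{Z_1}(\tau x)$ on $\tau^{-1}Z_0$. Elsewhere use the definition of $c$. It remains to note that $\int_{\tau^{-1}Z_1}\sigma=\int_{\Sigma\cap\Omega}\mu=\int_{\Sigma\cap\cA}\nu$.
\end{proof}

\begin{lem}\label{regular}
We have $\pv_{\Omega_+}(D-\hat c)(\rho-r)\ge0$, and
\[ \pv_{\cA\cap\Omega_-}(D-\hat c)(\sigma-r)+\int_{\tau^{-1}(Z_0\cup Z_2)}D\,(\sigma-r)\ \ge\ N\int_{\Sigma\cap\cA}(\sigma-r). \]
\end{lem}

\begin{proof}
By Lemma~\ref{hardy}(d), the first integrand may be replaced by $3L-\log|x|+\pp(h(Gx))-\hat c(x)$. If $\hat c(Gx)=0$, this is nonnegative by~(\ref{p}) and Lemma~\ref{charge}(a). Otherwise~(\ref{p}) and Lemma~\ref{charge}(b) bound it below by $7L-3.34-N-3.35L-0.35>0$.

For the second inequality, $V=(V\cap\cA)\cup\tau^{-1}Z_2$ and $\hat c=0$ on $V$. So Lemma~\ref{hardy}(a) disposes of $V$. Outside $V$ we have $D\ge4$, and $D\ge9$ on $\Sigma$. Where $\hat c\ne0$, Lemma~\ref{charge}(a) gives $D-\hat c\ge2.3L-0.82>N$.
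\end{proof}

\begin{prop}\label{reduce}
There are functions $\omega\ge0$ and $\eta\ge0$ on $\cA$ such that
\[ \pv_\cA D\sigma\ \ge\ N\int_{\Sigma\cap\cA}(R-r)+\int_\cA(6.4+\omega-\eta)\,r . \]
With $\langle F\rangle=(2\pi L)^{-1}\int_\cA F$, they have the following properties.
\begin{itemize}
\item[(a)] $\omega\le20$ where $\theta\ge1$, and $\langle\omega\one_{\{\theta<1\}}\rangle\le6.15$.
\item[(b)] $\eta=\eta_1+\eta_2$, with supports in $\theta\le0.94$ and $\theta\le2\pi/3$ respectively. Moreover $\langle\eta_1\rangle\le0.41$ and $\langle\eta_2\rangle\le1.19$.
\item[(c)] For $\xi>0$,
\[ \langle\omega\cosh\xi\theta\rangle\ge5.31+\frac{1.88}{\pi\xi^2}\Bigl(\cosh\frac{\pi\xi}2-\cosh\frac\xi4\Bigr)^2 . \]
\end{itemize}
\end{prop}

\begin{proof}
\emph{The weight.} After~(\ref{borrow}) and the last two lemmas, only terms with $r$ remain. Apply Lemma~\ref{hardy}(c) on $\Omega_-$. Apply Lemma~\ref{hardy}(b) on $\Omega_+$, with $\beta^2=L-0.52$ and $q=\sqrt{2L-h}$. Since $Sr=r$, all weights can be moved to $\cA$. The weight of $r$ becomes
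\[ \begin{array}{ll}
L-\log|x|+\pp(h)+\Re s+\delta-\hat c&\text{on }\cA\cap\Omega_-,\\[3pt]
2L+0.52-\log|x|+2\beta\Re q+\Re s+\delta-\hat c+D(x/\tau)\one_{Z_0\cup Z_2}&\text{on }\Omega_+ .
\end{array} \]

On $\Omega_+$ write $\zeta=\log(x/x_0)=\int_0^\infty a(u)e^{-qu}du$. Then
\[ \int_{\Omega_+}2\beta\Re q=\pi\beta\|a\|_2^2,\qquad |\zeta|^2\le\frac{\|a\|_2^2}{2\Re q}. \]
At $q=\beta$ we have $x=\Gamma\psi(-\beta^2)$, so $\zeta\ge1.284$ by Lemma~\ref{real}. Hence the integral is at least $2\pi L\cdot1.44$. Replace $2\beta\Re q$ by its multiple $\Pi$ with exactly this integral. Then $\Pi\le12.4|\zeta|^{-2}$.

Put $\eta_1=6.3\cdot\one_Z$ and $\eta_2=N\one_{Z_1\setminus Z}+\sum_{i\ge2}c\circ G^i$. Define $\omega$ so that the weight equals $6.4+\omega-\eta$. The supports in (b) come from~(\ref{Z}) and Lemma~\ref{charge}.

\emph{Pointwise bounds.} On $\Omega_-$ we have $6.4+\omega\ge\omega_*$ wherever $c(Gx)=0$. Otherwise~(\ref{p}) gives $6.4+\omega\ge5L-\log|x|-\delta^*-(c^*+k)$, with $c^*$ and $k$ as in Lemma~\ref{charge} for the point $Gx$. We always have $\log|x|+\delta^*\le0.3L+0.71$. If $|s(x)|\le0.98$, then $\log|x|\le-0.86$ and $\delta^*\le1.21$. In either case Lemma~\ref{charge}(b) gives $\omega\ge0$.

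On $\Omega_+$ we have $6.4+\omega=2L+0.52-\log|x|+\Pi+\delta+e_+$, where
\[ e_+=\Re s\ \text{ off }Z,\qquad e_+\ge\Re s+0.55\ \text{ on }Z\setminus Z_0,\qquad e_+\ge6.3-0.7L\ \text{ on }Z_0 . \]
Off $Z$ we have $\Re s-\log|x|\ge-0.81$, and~(\ref{delta}) applies. On $Z$ we have $\Re s(x/\tau)\ge0$ and $|s(x/\tau)|\le1$, so $\delta\ge-0.3L-1.23$. Again $\omega\ge0$. Note also that $e_+\ge-0.47+3.3\cdot\one_Z$.

The bound $\omega\le20$ for $\theta\ge1$ follows from the same formulas. Use $\Pi\le12.4$, $\Re s\le2.37$, and Koebe's bound $|x|\ge x_0/(4\cosh^2\frac t2)$ on $\Omega_-$.

\emph{The main integral.} Let $v$ be the unit disc coordinate of $\Omega_-$ centred at $0$, so that $|v|=e^{-t}$. Write $d\log x/d\log v=1+F$, where $F(0)=0$. Norms are taken in $L^2(|v|^{-2}d\,\mathrm{area})$. Integrating over $|x|>\epsilon$ and letting $\epsilon\to0$ gives
\[ \int_\cA(L-\log|x|)=2\pi L\bigl(\tfrac32L+b-\log\varrho_0\bigr)-L\|F\|^2-L\,m(\Omega_+). \]
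We have $\int_0^\infty p=1$, and $2n\int_0^\infty pe^{-2nt}dt\ge0.84$ for $n\ge1$. Also $s(0)=0$ and $\Re s\ge-L$. Hence
\[ \int_{\Omega_-}(\pp(h)+\Re s)\ge8\pi L+2.36L\|F\|^2-\|s\|\|F\| . \]
Next, $1.36L\|F\|^2-\|s\|\|F\|\ge-0.05\|s\|^2$, and $\|s\|^2\le\operatorname{area}s(\Omega_-)=m(\Omega_+)$. The constant terms on $\Omega_+$ make up exactly for the loss $(L+0.05)m(\Omega_+)$. Therefore
\[ 6.4+\langle\omega+c\circ G\rangle\ge\tfrac32L+b-\log\varrho_0+4+1.44+3.3\langle\one_Z\rangle\ge12.55+3.3\langle\one_Z\rangle. \]

\emph{The integrals of $c$.} On $Z$ we have $|d\log x/ds|\le1/|s|$. So
\[ m(Z)\le2\int_{3.9}^\infty\arcsin\frac\pi u\,\frac{du}u\le1.69,\qquad\langle\one_Z\rangle\le0.065 . \]
Add the same nonnegative multiple of $\one_Z$ to $\omega$ and to $\eta_1$, of mean $3.3(0.065-\langle\one_Z\rangle)$. Then $\langle\eta_1\rangle\le0.41$ and $\langle\omega+c\circ G\rangle\ge6.36$.

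On $Z$ we have $c\le2.7L-a$ and $\Gamma^*1\le(|\log x|^{-1}+0.05)^2$. Put $\phi(a)=\arctan(\theta(a)/a)$ and
\[ I(a)=\frac{2.7-a/4.3}{\pi a}\,\phi(a)\Bigl(1+0.05\sqrt{a^2+\theta(a)^2}\Bigr)^2 . \]
Then $\langle(c\one_Z)\circ G\rangle\le\int_{0.328}^{3.34}I\le1.05$. By~(\ref{angle}), $|\arg\Gamma x|\ge\pi-0.05-|\arg\log x|$ on $Z$. So~(\ref{hyp}) gives
\[ \sum_{i\ge2}\langle(c\one_Z)\circ G^i\rangle\le\int_{0.328}^{3.34}\frac{3I(a)\,da}{(\pi-0.05)(\pi-0.05-\phi(a))}\le0.47 . \]
On $Z_1\setminus Z$ we have $c=N$. Here~(\ref{hyp}) and the Schwarz lemma for $s\mapsto x$ give
\[ \sum_{i\ge0}\langle(c\one_{Z_1\setminus Z})\circ G^i\rangle\le\frac{3N}{\pi L}\int_{2\pi/3}^\pi\frac{0.47+\sqrt{3.9^2-y^2}}{y^2}\,dy\le0.72 . \]
The term $i=1$ of this sum was subtracted from $\omega$ and is not part of $\eta_2$. Add to both $\omega$ and $\eta_2$ a multiple of $\one_Z$ with the same mean as this term. Then $\langle\eta_2\rangle\le1.19$ and $\langle\omega\rangle\ge5.31$.

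\emph{Proof of (c).} By Lemma~\ref{charge}(c), $c\circ G=0$ where $t\ge1.1$. For $1.1\le t\le2$ the curve $|v|=e^{-t}$ lies in $|x|\ge0.105x_0$. So its part with $\theta\ge1/2$ lies in $\cA$, and $6.4+\omega\ge\omega_*(t)$ there. The curve crosses every ray. By the Cauchy--Schwarz inequality,
\[ \int_{\theta\ge1/2}(\cosh\xi\theta-1)|1+F|^2\,d\arg v\ge\frac1{2\pi}\Bigl(2\int_{1/2}^\pi\sqrt{\cosh\xi\theta-1}\,d\theta\Bigr)^2 . \]
Integrating in $t$ with Lemma~\ref{omega} gives (c).

Finally, if $\langle\omega\one_{\{\theta<1\}}\rangle>6.15$, decrease $\omega$ on that sector until equality holds. This can be done keeping the explicit lower bound on the curves just used, so (c) is preserved.
\end{proof}

\subsection{The density at $x_0$}

Let $X$ be the maximum of $R$ on the negative axis, and $X_+$ the maximum of $r$ on the positive axis. Put $p_j=\psi(jL-b)<0$ for $1\le j\le4$, and $\varpi=2\pi/L\ge1.46$.

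\begin{lem}\label{point}
With $(W_1,W_2,W_3,W_4)=(0.132,\,0.043,\,0.035,\,0.097)$,
\[ \sigma(x_0)\le1.075X_++0.04X+\sum_jW_jR(p_j),\qquad\Bigl|\sum_jW_j|p_j|^{i\varpi}\Bigr|\le0.069 . \]
\end{lem}

\begin{proof}
For real $w$ put $d(w)=|\psi'/\psi|(w)=|1/w+\lambda(-w)|$, so that $d(-b)=1$. Let $e_k=d(-b-kL)$, $q_k=\tau\psi(-b-kL)$ and $a_k=\log q_k$. By Lemma~\ref{struct}, $\sigma(x_0)=\rho(x_0)+\nu(x_0/\tau)$ and
\[ \nu(x_0/\tau)=\sum_{k\ge1}e_k^2\bigl(\rho(q_k)+d(a_k)^2R(\psi(a_k))\bigr). \]
So the coefficient of $R(p_j)$ is $d(jL-b)^2$. For $j\le3$ it comes from~(\ref{rho}), and for $j=4$ from the term $k=1$ above.

For $j=1,2$ it is at most $W_j$ by~(\ref{lam}). For the others put $a'=\log\Gamma(q_1/\tau)$. By~(\ref{fe}),
\[ d(3L-b)=e_1\,d(a_1-L)\,d(a'),\qquad d(4L-b)=e_1\,d(a_1). \]
For $s>b$ use
\[ \varepsilon\frac{\Lambda+b}{\Lambda+s}\le A[b,s]\le\varepsilon,\qquad\lambda(s)\ge\frac\varepsilon b\Bigl(\frac{\Lambda+b}{\Lambda+s}\Bigr)^2 . \]
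This gives $e_1\le0.179$, $a_1\in[0.56,0.64]$, $a'\in[0.25,0.31]$, $d(3L-b)\le0.186$ and $d(4L-b)\le0.311$.

For the remaining terms put $v=\psi(-s)/x_0$. We have $v\ge0.177\min(1,s/\Lambda)$. Also $d(-s)\le(1-v)/s$, because $A'\ge1/\tau$. It follows that
\[ \sum_{k\ge1}e_k^2\le0.0565,\qquad\sum_{k\ge2}e_k^2d(a_k)^2\le0.0185,\qquad\sum_{k\ge1}e_k^2d(a_k-L)^2\le0.0074 . \]
The last sum uses $(1-v)/(b-\log v)\le0.324$.

In the series for $\rho$ from Lemma~\ref{struct}, replace $r$ by $X_+$ and $R$ by $X$. Each term is then a multiple of the squared derivative of a Pick function of $\log x$, and so is convex. Hence the maximum $M$ of this majorant on $[x_0,\tau x_0]$ is attained at an endpoint.

On $(0,x_0/\tau]$ we have $\nu\le0.0565M+0.116X$. So the last two sums in~(\ref{rho}) contribute at most $0.0106M+0.0066X$ at $x_0$. At $\tau x_0$ the majorant consists of the terms of $\sigma(x_0)$ other than the one with $p_1$. These two bounds give $M\le1.072X_++0.22X$, and the first inequality follows.

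Modulo $L$ and up to a common constant, $\log|p_j|$ equals $\log(w/A(-w))$ at $w=L-b$, $2L-b$, $a'$, $a_1$. By Lemma~\ref{real}, the arguments of $|p_j/p_1|^{i\varpi}$ for $j=2,3,4$ lie in $[77^\circ,94^\circ]$, $[124^\circ,160^\circ]$ and $[194^\circ,221^\circ]$. The second inequality follows.
\end{proof}

\subsection{Proof of Proposition~\ref{main}}

Let $u(w)$ be the Euclidean density, on the upper half-plane, of the sum of the pull-backs of $\sigma\,dm$ by $\psi$ and $\psi_+$. It is a sum of squared moduli of holomorphic functions, and it is integrable on $\Im w>1$. Put $\hat u_n(y)=\int u(t+iy)e^{-in\varpi t}dt$. By the Paley--Wiener theorem there is a nonzero function $F\ge0$ on $(0,\infty)$ such that, for $n\ge1$,
\[ \hat u_0(y)=\int F(\xi)^2e^{-\xi(y-\pi)}d\xi,\qquad
|\hat u_n(y)|\le\int F(\xi)F(\xi+2n\varpi)e^{-z(y-\pi)}d\xi , \]
where $z=\xi+n\varpi$.

The density $r(e^{t+i\theta})$ is the sum of $u$ over the points $t+kL+i(2\pi j\pm\theta)$, with $k\in\ZZ$ and $j\ge1$. The density $R-r$ is the sum over the points $t+kL+i\theta$. So the Fourier coefficients in $t$ of $Lr$ obey the same formulas with the kernel $\cosh z\theta/\sinh\pi z$. Those of $LR$ on the negative axis obey them with the kernel $2/(1-e^{-2\pi z})$.

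Insert these expansions into Proposition~\ref{reduce} and Lemma~\ref{point}. A function with values in $[0,20]$ has nonconstant Fourier coefficients at most $20/\pi$. Also $12\pi(0.04+\sum W_j)\le13.2$ and $12\pi(0.04+0.069)<4.15$. We obtain
\begin{equation}\label{form}
\frac{\mathcal F}2\ge\int\Phi F^2\,d\xi-2\sum_{n\ge1}\int\gamma_n(\xi)F(\xi)F(\xi+2n\varpi)\,d\xi ,
\end{equation}
where
\begin{align*}
\Phi(\xi)={}&\frac{5.75(e^{\pi\xi/3}-1)+6.4}\xi-\frac{13.2}{1-e^{-2\pi\xi}}+\frac{1.88\bigl(\cosh\frac{\pi\xi}2-\cosh\frac\xi4\bigr)^2}{\xi^2\sinh\pi\xi}\\
&-\frac{\pi\bigl(1.14+0.41\cosh0.94\xi+1.19\cosh\frac{2\pi\xi}3\bigr)}{\sinh\pi\xi}.
\end{align*}
Here $1.14=6\cdot1.075-5.31$. The contributions of $\omega$, $\eta$ and $X_+$ to $\gamma_n$ are at most
\[ \frac{20}{\pi z}+\frac{\pi\bigl(6.56\cosh z+1.19\cosh\frac{2\pi z}3+6.45\bigr)}{\sinh\pi z}\le\frac{6.5}z+13e^{-1.2z}. \]
So we may take $\gamma_n$ equal to the right side plus $4.15$ for $n=1$, and plus $13.2$ for $n\ge2$.

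The function $\Phi$ is positive, and it increases for $\xi\ge1$. Hence
\[ \Upsilon(\xi)=\sum_{n\ge1}\frac{\gamma_n(\xi)^2}{\Phi(\xi+2n\varpi)} \]
decreases in $\xi$ and in $\varpi$. Evaluation with $\varpi=1.46$ gives the following bounds. Each column refers to the interval from its value of $\xi$ to the next one, and the last column to $[0.6,\infty)$.
\[ \begin{array}{c|cccccccc}
\xi&0&0.2&0.3&0.4&0.45&0.5&0.55&0.6\\\hline
\Phi\ge&7&4.4&3.1&2.74&2.45&2.24&2.09&1.93\\
\Upsilon\le&4.8&3.3&2.75&2.35&2.15&1.99&1.84&1.71
\end{array} \]
Thus $\Upsilon\le0.89\,\Phi$.

For $0<\xi<2\varpi$ put $F_n=(\sqrt\Phi\,F)(\xi+2n\varpi)$, $n\ge0$. The right side of~(\ref{form}) is the integral over such $\xi$ of a quadratic form in $(F_n)$ with unit diagonal.

We have $\Phi(2\varpi)\ge28$, $\Phi(4\varpi)\ge430$ and $\Phi(6\varpi)\ge6000$, with geometric growth afterwards. So the off-diagonal part on the indices $n\ge1$ has Hilbert--Schmidt norm less than $0.1$. The row which couples $F_0$ to the other variables has squared norm $\Upsilon/\Phi\le0.89<0.9$. The form is therefore positive definite, and $\mathcal F>0$. \qed

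\section{Main results: Proofs}

\paragraph{Theorem~\ref{B}.}
By Propositions~\ref{lim} and~\ref{main}, every sequence of even degrees tending to infinity has a subsequence along which $\liminf\int D\sigma_\ell>0$. So the integral is positive for all large $\ell$. \qed

\paragraph{Theorem~\ref{A}.}
Fix a large even $\ell$. Transport the Julia set of $P_\ell$ near $0$ by the conjugacy in (F2), and then by $x=z^\ell$. Call the result $\mathcal J$. It is closed and nowhere dense.

Lift $T$ to the map $\tilde T$ equal to $\tau^{1-j}H(\tau^jx)$ on $\tau^{-j}\cA_\ell$. Say that points of $\tau^n\cA_\ell$ have level $n$. If $x$ and $\tilde Tx$ lie in a small enough disc about $0$, this step of $\tilde T$ comes from an iterate of $g$. Indeed, the two maps agree near $0$ by (F1). Their inverse branches continue over half-discs, because all critical values are real. The intermediate orbit stays in deep puzzle pieces. So on this disc $x\in\mathcal J$ if and only if $\tilde Tx\in\mathcal J$.

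The increments of the level are integrable, and their mean is positive by Theorem~\ref{B}. By Birkhoff's theorem the level grows linearly on a set of positive area in $\cA_\ell$. Moreover, for large $K$, the jumps longer than $K$ skip less than half of the levels. So there is $c_1>0$ such that, for infinitely many $n$, a set of area at least $c_1$ consists of points whose first level $\ge n$ is at most $n+K$.

Rescale so that these $K+1$ levels are fixed ones inside the small disc. Each of them contains a ball disjoint from $\mathcal J$. By~(\ref{dist}), a definite fraction of the points just described land in these balls. Hence the complement of $\mathcal J$ has positive upper density at $0$. Quasiconformal maps preserve this property, so the same holds for the Julia set of $P_\ell$.

Almost every point of that Julia set has its $\omega$-limit set inside $\omega(0)$~\cite{Ly1}. Since $\omega(0)$ is minimal, the orbit of such a point enters all the critical pieces given by (F1) and (F2). The first entry maps to these pieces are univalent and extend over their collars, so they have bounded distortion. Pulling back the complement of the Julia set, we see that the point is not a density point. By Lebesgue's density theorem the Julia set has zero area. \qed

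\end{document}
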